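\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Collapse for the fractional Schr\"odinger equation]
{Finite time collapse and instability of ground states\\
for the fractional Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that radial solutions with negative energy of the mass-critical
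equation
$$\mathrm i\,\partial_tu=\Ds u-|u|^{4s/N}u$$
blow up in finite time, for every $s\ge 1/2$, every $N\ge2$ and arbitrarily
large mass. This rules out the infinite time alternative in the theorems of
Boulenger, Himmelsbach and Lenzmann ($1/2<s<1$) and of Boulenger and Lenzmann
($s=2$). The result extends to external potentials. For $N=1$ it holds for even
solutions below twice the critical mass, and this includes the cubic half-wave
equation. We also obtain finite time blow-up for the radial mass-supercritical
half-wave equation. As a consequence, for $1/2\le s<1$ the corresponding ground
states are strongly unstable.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the focusing fractional Schr\"odinger equation
\begin{equation}\label{eq:eps}
\mathrm i\e\,\partial_t\psi=\e^{2s}\Ds\psi+V(x)\psi-|\psi|^{p-1}\psi,
\qquad t\ge0,\quad x\in\R^N.
\end{equation}
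Here $\e>0$, the operator $\Ds$ is the Fourier multiplier with symbol
$|\xi|^{2s}$, and $p>1$ is energy-subcritical, that is $(N-2s)p<N+2s$. We are
mostly interested in $1/2\le s<1$, but every $s\ge1/2$ is allowed. The potential
is real and satisfies
\begin{equation}\label{eq:V}
V\in C^1(\R^N),\qquad V,\ \nabla V\in L^\infty,\qquad
\lim_{|x|\to\infty}x\cdot\nabla V(x)=0.
\end{equation}

For $0<s<1$ much is known about the standing waves of \eqref{eq:eps}. By the work
of Frank, Lenzmann and Silvestre \cite{FL,FLS}, the equation $\Ds Q+Q=Q^p$ has a
unique positive radial ground state $Q$. It belongs to $H^{2s+1}$ and optimizes
the Gagliardo--Nirenberg inequality between $L^2$, $\dot H^s$ and $L^{p+1}$.
D\'avila, del Pino and Wei \cite{DdW} built solutions of
\begin{equation}\label{eq:stat}
\e^{2s}\Ds u+V(x)u=u^p
\end{equation}
out of rescaled copies of $Q$. Fall, Mahmoudi and Valdinoci \cite{FMV} showed
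that the ground states of \eqref{eq:stat} concentrate at the minimum of $V$ as
$\e\to0$. We ask what the flow does to such states: if their amplitude is
slightly increased, does the solution collapse in finite time? More generally,
does negative energy force collapse?

Rescaling $t$ and $x$ replaces $V$ with $V(\e\,\cdot)$, which again satisfies
\eqref{eq:V}. So it is enough to consider
\begin{equation}\label{eq:main}
\mathrm i\,\partial_tu=\Ds u+V(x)u-|u|^{p-1}u,\qquad u(0)=u_0 .
\end{equation}
The mass, the kinetic energy and the energy are
\begin{gather*}
M(u):=\int|u|^2,\qquad K(u):=\int|\xi|^{2s}|\widehat u|^2,\\
E(u):=\frac12K(u)+\frac12\int V|u|^2-\frac1{p+1}\int|u|^{p+1}.
\end{gather*}
A \emph{strong solution} on $[0,T)$ is a solution in
$L^\infty_{\rm loc}([0,T);H^{2s})\cap W^{1,\infty}_{\rm loc}([0,T);L^2)$. Such a
solution conserves $M$ and $E$. For $p<1+4s/N$ these two quantities control $K$.
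The first exponent at which collapse is possible is therefore the mass-critical
one,
\begin{equation}\label{eq:crit}
p=1+\frac{4s}N .
\end{equation}
For this exponent we denote by $m_*>0$ the largest constant such that
\begin{equation}\label{eq:GN}
\frac2{p+1}\int|u|^{p+1}\le\Big(\frac{M(u)}{m_*}\Big)^{2s/N}K(u)
\qquad\text{for all }u\in H^s.
\end{equation}
If $s<1$ then $m_*=M(Q)$. Strong solutions with $M(u_0)<m_*$ stay bounded in
$H^s$.

Let us review what is known when $V=0$. For $s=1$ and $p\ge1+4/N$, negative
energy leads to finite time blow-up by the variance identity, see Glassey
\cite{Gl}, and by its localization for radial data, due to Ogawa and Tsutsumi
\cite{OT}. For $s\ne1$ the mass current is not proportional to the momentum
density, and the variance identity is lost. Fr\"ohlich and Lenzmann \cite{FrL}
found a substitute for the Newtonian Hartree nonlinearity. For power
nonlinearities, Boulenger, Himmelsbach and Lenzmann \cite{BHL} proved finite
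time blow-up of radial negative energy solutions in $C([0,T);H^{2s})$ when
$N\ge2$, $1/2<s<1$ and $1+4s/N<p<1+4s$. In the case \eqref{eq:crit} they obtained
an alternative: either $T<\infty$, or $K(u(t))\ge ct^{2s}$ for large $t$. An
analogous alternative was left open by Boulenger and Lenzmann \cite{BL} for
$s=2$. Numerical evidence of collapse is given in \cite{KSM}.

The finite time results that we know of in the case \eqref{eq:crit} with $s<1$
concern solutions close to the soliton. They include the minimal mass solutions
of Krieger, Lenzmann and Rapha\"el \cite{KLR} and of Georgiev and Li \cite{GL}
for $s=1/2$. They also include the theorem of Lan \cite{Lan} on negative energy
solutions with $N=1$, $s$ close to $1$ and mass close to $m_*$.

Our main result excludes the infinite time alternative. It needs less than
radial symmetry. We say that a function $u$ is \emph{admissible} in either of the
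following situations:
\begin{itemize}
\item[(S1)] $N\ge2$, and $|u|$ is invariant under a fixed closed subgroup
$\Gamma\subset O(N)$ whose orbits in $\R^N\setminus\{0\}$ are all infinite;
\item[(S2)] $N=1$, $|u|$ is even and $M(u)<2m_*$.
\end{itemize}
Condition (S1) covers radial functions, planar vortices, and functions invariant
under $O(N_1)\times O(N_2)$ with $N_1,N_2\ge2$. It puts no restriction on the
mass.

\begin{Theorem}\label{th:main}
Let $s\ge1/2$ and assume \eqref{eq:V} and \eqref{eq:crit}. Let $u$ be a strong
solution of \eqref{eq:main} on $[0,T)$ such that $u(t)$ is admissible for all
$t$. If
\begin{equation}\label{eq:d}
d(u_0):=M(u_0)\inf_{\R^N}\big(2sV+x\cdot\nabla V\big)-4sE(u_0)>0,
\end{equation}
then $T<\infty$. In particular, when $V=0$ this holds whenever $E(u_0)<0$.
\end{Theorem}

For $s=1/2$ and $V=0$, strong solutions exist locally in time for data in
$H^1(\R)$, see \cite{KLR}, and for radial data in $H^1(\R^N)$, see \cite{BGV}.
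For $s>1/2$ we give a complete statement in the energy space. It shows that the
singularity is a true collapse and not merely a loss of higher regularity. When
$N=1$, ``radial'' means ``even''.

\begin{Theorem}\label{th:energy}
Let $s>1/2$, assume \eqref{eq:V} and \eqref{eq:crit}, and let $V$ be radial. For
every radial $u_0\in H^s$, problem \eqref{eq:main} has a unique maximal radial
solution $u\in L^\infty_{\rm loc}([0,T);H^s)\cap C([0,T);L^2)$. Suppose that
$d(u_0)>0$ and, if $N=1$, that $M(u_0)<2m_*$. Then
$$T<\infty\qquad\text{and}\qquad\lim_{t\to T}K(u(t))=\infty.$$
If $N\ge2$, then also $\liminf_{t\to T}\int_{|x|<r}|u(t)|^2\ge m_*$ for every
$r>0$.
\end{Theorem}

At the endpoint $s=1/2$ the supercritical case is not covered by \cite{BHL}
either. There Bellazzini, Georgiev and Visciglia \cite{BGV} obtained an
alternative between finite time blow-up and exponential growth. We remove the
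second possibility.

\begin{Theorem}\label{th:half}
Let $s=1/2$, $N\ge2$, $V=0$ and $1+\frac2N<p<\frac{N+1}{N-1}$. Set
$\tau:=\frac{p+1-N(p-1)}{N(p-1)-2}$. Let $u$ be a radial strong solution of
\eqref{eq:main} on $[0,T)$. If $E(u_0)<0$, or more generally if
\begin{equation}\label{eq:below}
E(u_0)M(u_0)^\tau<E(Q)M(Q)^\tau\quad\text{and}\quad
K(u_0)M(u_0)^\tau>K(Q)M(Q)^\tau,
\end{equation}
then $T<\infty$.
\end{Theorem}

We can now answer the question about ground states. As in \cite{FMV}, a ground
state of \eqref{eq:stat} is a positive solution which minimizes
$\big(\e^{2s}K(u)+\int Vu^2\big)/\|u\|_{L^{p+1}}^2$.

\begin{Corollary}\label{cor}
{\rm(i)} Let $V=0$. Suppose that $1/2\le s<1$ and \eqref{eq:crit} holds, or that
$s,N,p$ are as in Theorem \ref{th:half}. Let $a>1$, with $a<\sqrt2$ if $N=1$.
Then the radial solution with datum $aQ$ blows up in finite time. Thus
$e^{\mathrm it}Q$ is strongly unstable.

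{\rm(ii)} Let $1/2<s<1$ and $N\ge2$, and assume \eqref{eq:V} and \eqref{eq:crit}.
Let $V$ be radial and nondecreasing, with $V(0)>0$, and let $u_\e$ be a radial
ground state of \eqref{eq:stat}. For every $a>1$ and all sufficiently small $\e$,
the solution of \eqref{eq:eps} with datum $au_\e$ blows up in finite time.
\end{Corollary}

We do not treat $s<1/2$, where the kinetic energy does not control the momentum,
nor data without any symmetry.

Let us describe the idea behind Theorem \ref{th:main}. Let $P(t,r)$ be a smoothed
version of the total radial momentum in $\{|x|>r\}$. The localized virial of
\cite{OT,BHL} can be written as $\int_0^RP\,dr$, and negative energy drives it to
$-\infty$ at a linear rate. In place of the variance we use
\begin{equation}\label{eq:F}
F(t):=\int_0^Rr^{2s}P_-(t,r)\,dr\ge0,\qquad P_\pm:=\max\{\pm P,0\}.
\end{equation}
Because of the symmetry, $P(\cdot,r)$ is increasing up to an error of size
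$r^{-1-2s}$ times the mass located at distance about $r$ from the origin. With
the weight $r^{2s}$, the errors of all scales add up to a multiple of the total
mass. On the set where $P<0$, the gain in the monotonicity controls the virial.
Hence $F'\le C-ct$, which cannot go on forever.

The multiplier defining $P$ is of Morawetz type \cite{Mo}. Virial estimates over a
whole range of radii were used for $s=1$, for other purposes, in \cite{MR,MRS}.
We have not seen the functional \eqref{eq:F} in the literature.

Section \ref{s:ann} contains estimates on a single annulus, which are summed over
all scales in Section \ref{s:mono}. Theorem \ref{th:main} is proved in Section
\ref{s:main}. Sections \ref{s:energy}, \ref{s:half} and \ref{s:cor} deal with
Theorem \ref{th:energy}, Theorem \ref{th:half} and Corollary \ref{cor}, in this
order.

\section{Estimates on an annulus: preliminary work for the proof of Theorem
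\ref{th:main}}\label{s:ann}

Positive constants $c,C$ may depend on $N,s,p,V,\Gamma$ and on an upper bound for
the mass. In case (S2) they may also depend on a positive lower bound for
$2m_*-M(u)$. We write $H:=\Ds$ and $\langle f,g\rangle:=\int\bar fg$. We denote by
$G=(G_1,\dots,G_N)$ the multiplier with symbol $\mathrm i\xi|\xi|^{s-1}$, so that
$K(u)=\int|Gu|^2$.

Given a real, bounded and Lipschitz vector field $Y$, consider the
skew-symmetric operator $\Lambda_Y:=Y\cdot\nabla+\frac12\dive Y$. For
$u\in H^{2s}\subset H^1$ we define
\begin{align*}
\cM_Y(u)&:=\im\langle u,\Lambda_Yu\rangle=\im\int\bar u\,Y\cdot\nabla u,\\
\cK_Y(u)&:=2\re\langle Hu,\Lambda_Yu\rangle,\\
\cS_Y(u)&:=2s\re\sum_{j,k}\int\partial_jY_k\,\overline{G_ju}\,G_ku,\\
\cB_Y(u)&:=\cK_Y(u)-\frac{p-1}{p+1}\int(\dive Y)|u|^{p+1}.
\end{align*}
Multiplication by $Y$ is bounded on $L^2$ and on $H^1$, hence on $H^{1/2}$.
Therefore
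\begin{equation}\label{eq:Mbound}
|\cM_Y(u)|\le C\|Y\|_{W^{1,\infty}}\|u\|_{H^{1/2}}^2 .
\end{equation}

A strong solution is weakly continuous in $H^{2s}$, continuous in
$H^s\cap L^{2p}$, and locally Lipschitz in $L^2$. Taking difference quotients, one
sees that $M$, $E$ and $\cM_Y$ are locally Lipschitz along it, that $M$ and $E$ are
constant, and that $\frac d{dt}\cM_Y(u)=2\im\langle\partial_tu,\Lambda_Yu\rangle$
for a.e.\ $t$. Inserting the equation and using
$2\re(\bar u\Lambda_Yu)=\dive(Y|u|^2)$, we get
\begin{equation}\label{eq:virial}
\frac d{dt}\cM_Y(u)=\cB_Y(u)-\int Y\cdot\nabla V\,|u|^2 .
\end{equation}

For $r>0$ let $u_r(x):=r^{N/2}u(rx)$. This dilation preserves mass and
admissibility, and
\begin{equation}\label{eq:scale}
\cM_{Y(\cdot/r)}(u)=r^{-1}\cM_Y(u_r),\qquad
\cK_{Y(\cdot/r)}(u)=r^{-1-2s}\cK_Y(u_r).
\end{equation}
The form $\cS$ scales like $\cK$, and so does $\cB$ when \eqref{eq:crit} holds.

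Let $A_j:=\{2^{-j}<|x|<2^j\}$. We measure the kinetic energy and the mass near the
unit sphere by
$$\kappa(u):=\int_{A_3}|Gu|^2,\qquad
\mu(u):=\int\min\{|x|,|x|^{-1}\}^{1/2}|u|^2 .$$
Directly from the definitions,
\begin{equation}\label{eq:mu}
\begin{gathered}
\kappa(u_r)=r^{2s}\int_{rA_3}|Gu|^2,\qquad
\mu(u_r)\le\max\{r,r^{-1}\}^{1/2}\mu(u),\\
\int_0^\infty\mu(u_r)\,\frac{dr}r=4M(u).
\end{gathered}
\end{equation}
We also fix a radial $\eta\in C_c^\infty(A_2;[0,1])$ equal to $1$ near
$\overline{A_1}$.

The first lemma requires no symmetry. Its proof uses only the composition formula
and the Sobolev boundedness of pseudodifferential operators with symbols in
$S^m_{1,0}$, see \cite[Chapter VI]{St}.

\begin{Lemma}\label{lem:loc}
Let $Y\in C_c^\infty(A_1;\R^N)$ and $\phi\in C_c^\infty(A_1;\R)$. For all
$u\in H^{2s}$ and $\theta\in(0,1]$,
\begin{gather}
\|\eta u\|_{H^s}^2+|\cM_Y(u)|\le C\big(\kappa(u)+\mu(u)\big),\label{eq:loc1}\\
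|\cK_Y(u)-\cS_Y(u)|+\Big|K(\phi u)-\int\phi^2|Gu|^2\Big|
\le C\big(\theta\kappa(u)+\theta^{1-2s}\mu(u)\big).\label{eq:loc2}
\end{gather}
The constant depends on $Y$ and $\phi$ only through bounds on finitely many
derivatives.
\end{Lemma}

\begin{proof}
Away from the origin, the convolution kernels of $H$ and $G$ are smooth and
homogeneous of degrees $-N-2s$ and $-N-s$. Moreover, the Cauchy--Schwarz
inequality gives $\int(1+|y|)^{-N-s}|u|\le C\mu(u)^{1/2}$. Hence, if
$\zeta\in C_c^\infty$ equals $1$ near $\overline{A_j}$, then for every $k$
\begin{equation}\label{eq: far}
\|H((1-\zeta)u)\|_{C^k(A_j)}+\|G((1-\zeta)u)\|_{C^k(A_j)}\le C_k\,\mu(u)^{1/2}.
\end{equation}

Choose $\eta_1\in C_c^\infty(A_3)$ equal to $1$ near $\operatorname{supp}\eta$,
and $\eta_2\in C_c^\infty(A_4)$ equal to $1$ near $\overline{A_3}$. Set
$v:=\eta_2u$. By \eqref{eq: far},
$$\|v\|_{L^2}^2\le C\mu(u),\qquad
\|\eta_1Gv\|_{L^2}^2\le C\big(\kappa(u)+\mu(u)\big).$$
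Let $h\in C_c^\infty$ equal $1$ near $0$, and let $\Pi$ be the multiplier of order
$-s$ with symbol $-\mathrm i(1-h(\xi))\xi|\xi|^{-s-1}$. Then
$v=h(D)v+\Pi\cdot Gv$, so that
$$\eta u=\eta\,h(D)v+\eta\,\Pi\cdot(\eta_1Gv)+\eta\,\Pi\cdot\big((1-\eta_1)Gv\big).$$
The operators $\eta h(D)$ and $\eta\Pi(1-\eta_1)$ are smoothing, and
$\|Gv\|_{H^{-s}}\le C\|v\|_{L^2}$. This gives the bound for $\|\eta u\|_{H^s}$.
Since $\cM_Y(u)=\cM_Y(\eta u)$ and $s\ge1/2$, the rest of \eqref{eq:loc1} follows
from \eqref{eq:Mbound}.

To prove \eqref{eq:loc2}, write $u=\eta u+(1-\eta)u$ and expand the quadratic
forms. Note that $\Lambda_Y$ and $\phi$ annihilate $(1-\eta)u$. In each remaining
term that contains $(1-\eta)u$, we move all the operators onto this factor and
use \eqref{eq: far}. These terms are $O(\mu(u))$.

We are left with the quadratic forms, evaluated at $\eta u$, of
$$[H,\Lambda_Y]-s\sum_{j,k}G_j^*(\partial_jY_k+\partial_kY_j)G_k
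\qquad\text{and}\qquad \phi H\phi-\sum_jG_j^*\phi^2G_j .$$
Cutting off the symbols of $H$ and $G$ near $\xi=0$ changes these operators by
$L^2$-bounded ones. After this change, the two terms of the first difference have
the same principal symbol $2s|\xi|^{2s-2}\sum\xi_j\xi_k\partial_jY_k$. Those of
the second have the same principal symbol $\phi^2|\xi|^{2s}$. So both differences
have order $2s-1$, and their forms are bounded by
$$C\|\eta u\|^2_{H^{s-1/2}}\le
C\big(\theta\|\eta u\|_{H^s}^2+\theta^{1-2s}\|\eta u\|_{L^2}^2\big).$$
We conclude by \eqref{eq:loc1}.
\end{proof}

Under (S1) the nonlinear term is of lower order away from the origin.

\begin{Lemma}\label{lem:nl}
Assume \eqref{eq:crit} and let $u\in H^{2s}$ satisfy {\rm(S1)}. For all
$\theta\in(0,1]$,
$$\int_{A_1}|u|^{p+1}\le C\big(\theta\kappa(u)+\theta^{1-N}\mu(u)\big).$$
\end{Lemma}

\begin{proof}
For $f\in H^s$ and $w>0$ we have
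\begin{equation}\label{eq:locGN}
\int|f|^{p+1}\le C\Big(\sup_{y\in\R^N}\int_{B(y,w)}|f|^2\Big)^{2s/N}
\big(K(f)+w^{-2s}M(f)\big).
\end{equation}
Indeed, by scaling we may take $w=1$. Let $\{\phi_j\}$ be a partition of unity made
of lattice translates of a smooth function supported in the unit ball. We apply
\eqref{eq:GN} to each $\phi_jf$ and use
$\sum\|\phi_jf\|_{H^s}^2\le C\|f\|_{H^s}^2$. The last bound is clear for integer
$s$, and follows in general by interpolation.

The orbits of the identity component of $\Gamma$ in the unit sphere are connected,
and none is a point. By compactness their diameters are bounded below. Hence, for
$|y|\ge1/8$ and $w\le1/8$, the orbit of $y$ contains at least $c/w$ points at
mutual distance at least $2w$. Thus $f:=\eta u$ satisfies
$\int_{B(y,w)}|f|^2\le CwM(u)$ for all $y$ and all $w\le1$. Now take
$w:=\theta^{N/(2s)}$ in \eqref{eq:locGN} and use \eqref{eq:loc1}.
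\end{proof}

\section{Almost monotonicity of the exterior momentum}\label{s:mono}

Set $\alpha:=1/N$ and $\lambda:=4^{-\alpha}$. Fix $\chi\in C^\infty(0,\infty)$ such
that $\chi'>0$ everywhere,
$$\chi(\rho)=c\rho^{2s+2}\ \text{ for }\rho\le1/2,\qquad
\chi(\rho)=1-\rho^{-\alpha}\ \text{ for }\rho\ge2 .$$
The function $a(\rho):=\chi(\rho)/\rho$ satisfies
\begin{equation}\label{eq:chi}
a(\rho)\le C\min\{\rho^{2s+1},\rho^{-1}\},\qquad
c\chi'(\rho)\le a(\rho)\min\{1,\rho^{-\alpha}\}\le C\chi'(\rho).
\end{equation}
Moreover $\log\chi'$ is a Lipschitz function of $\log\rho$. We define
$$X(x):=a(|x|)\,x,\qquad Z(x):=X(x)-(1+\lambda)X(x/4)+\lambda X(x/16),$$
and
$$K_\chi(u):=\int\chi'(|x|)\,|Gu|^2 .$$
The coefficients in $Z$ cancel both $1$ and $\rho^{-\alpha}$, so $Z(x)=0$ for
$|x|\ge32$. The matrix $DX$ is symmetric, with eigenvalue $\chi'$ in the radial
direction and $a$ in the others. Therefore
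\begin{equation}\label{eq:pos}
\cS_X(u)\ge cK_\chi(u),\qquad 0\le\dive X\le Ca(|x|).
\end{equation}

\begin{Lemma}\label{lem:mono}
For all $u\in H^{2s}$ and $\theta\in(0,1]$,
\begin{gather}
|\cK_X(u)-\cS_X(u)|\le\theta K_\chi(u)+C_\theta\,\mu(u),\label{eq:KS}\\
|\cM_Z(u)|\le C\big(K_\chi(u)+\mu(u)\big).\label{eq:MZ}
\end{gather}
If \eqref{eq:crit} holds and $u$ is admissible, then
\begin{equation}\label{eq:mono}
\cB_X(u)\ge c\,|\cM_Z(u)|-C\mu(u).
\end{equation}
\end{Lemma}

\begin{proof}
All sums below run over $\rho\in2^{\mathbb Z}$. A dyadic partition of unity gives
$$X=\sum\chi(\rho)Y_\rho(\cdot/\rho),\qquad
Z=\sum_{\rho\le32}\chi(\rho)Z_\rho(\cdot/\rho),$$
where $Y_\rho,Z_\rho\in C_c^\infty(A_1;\R^N)$ have derivatives of each order
bounded uniformly in $\rho$. These series and their first derivatives converge
boundedly, so the forms $\cM,\cK,\cS$ can be summed term by term.

Let $\beta:=\max\{N-1,2s-1\}$ and $\theta_\rho:=\theta\min\{1,\rho^{-\alpha}\}$.
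We claim that
\begin{equation}\label{eq:sum}
\sum\chi(\rho)\rho^{-1-2s}
\Big(\theta_\rho\kappa(u_\rho)+\theta_\rho^{-\beta}\mu(u_\rho)\Big)
\le C\theta K_\chi(u)+C\theta^{-\beta}\mu(u).
\end{equation}
By \eqref{eq:mu} and \eqref{eq:chi}, the terms containing $\kappa$ are at most
$C\theta\int_{\rho A_3}\chi'|Gu|^2$, and the annuli $\rho A_3$ have bounded overlap.
Since $\alpha\beta\le2s$, we have
$$\chi(\rho)\rho^{-1-2s}\theta_\rho^{-\beta}\le
C\theta^{-\beta}\min\{\rho,\rho^{-1}\}.$$
So the terms containing $\mu$ are at most
$C\theta^{-\beta}\min\{\rho,\rho^{-1}\}^{1/2}\mu(u)$, by \eqref{eq:mu}. This proves
\eqref{eq:sum}.

We apply \eqref{eq:loc2} to $u_\rho$, $Y_\rho$ and $\theta_\rho$. Then
\eqref{eq:scale} and \eqref{eq:sum} give \eqref{eq:KS}, after renaming $\theta$.
Similarly, by \eqref{eq:loc1},
$$|\cM_Z(u)|\le C\sum_{\rho\le32}\chi(\rho)\rho^{-1}
\big(\kappa(u_\rho)+\mu(u_\rho)\big),$$
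and \eqref{eq:MZ} follows from \eqref{eq:sum} with $\theta=1$.

In view of \eqref{eq:MZ}, inequality \eqref{eq:mono} will follow from
\begin{equation}\label{eq:goal}
\cB_X(u)\ge cK_\chi(u)-C\mu(u).
\end{equation}

\emph{Case} (S1). By \eqref{eq:pos} and scaling,
$$\int(\dive X)|u|^{p+1}\le
C\sum\chi(\rho)\rho^{-1-2s}\int_{A_1}|u_\rho|^{p+1}.$$
By Lemma \ref{lem:nl} and \eqref{eq:sum}, this is at most
$C\theta K_\chi(u)+C_\theta\mu(u)$. Taking $\theta$ small, we obtain
\eqref{eq:goal} from \eqref{eq:pos} and \eqref{eq:KS}.

\emph{Case} (S2). Now $\cS_X=2sK_\chi$, $\dive X=\chi'(|x|)$ and $p-1=4s$. By
\eqref{eq:KS} it is enough to find $q'<1$ such that
\begin{equation}\label{eq:1d}
\frac2{p+1}\int\chi'(|x|)|u|^{p+1}\le q'K_\chi(u)+C\mu(u).
\end{equation}
Let $q:=(M(u)/2m_*)^{2s}<1$. Given a small $\delta>0$, choose a nonzero
$\phi\in C_c^\infty((1,1+\delta);[0,1])$ such that
$$\int\phi^2\,\frac{dx}x\le(1+\delta)\int\phi^{p+1}\,\frac{dx}x .$$
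As $|u|$ is even, $M(\phi u_\rho)\le M(u)/2$ for every $\rho>0$. Hence
\eqref{eq:GN} and \eqref{eq:loc2} give
$$\frac2{p+1}\int\phi^{p+1}|u_\rho|^{p+1}\le
q\int\phi^2|Gu_\rho|^2+C_\delta\theta\,\kappa(u_\rho)
+C_{\delta,\theta}\,\mu(u_\rho).$$
The same holds with $\phi(-x)$ in place of $\phi(x)$. We add the two inequalities,
multiply by $\chi'(\rho)\rho^{-2s}$ and integrate with respect to $d\rho/\rho$.
On the support of $\phi(|x|/\rho)$ we have $\chi'(\rho)=(1+O(\delta))\chi'(|x|)$.
Also, the function $\chi'(\rho)\rho^{-2s}\max\{\rho,\rho^{-1}\}^{1/2}$ is
integrable with respect to $d\rho/\rho$. Using \eqref{eq:mu}, we obtain
\eqref{eq:1d} with $q'=(1+C\delta)q+C_\delta\theta$. This is less than $1$ if we
first choose $\delta$ and then $\theta$.
\end{proof}

The localized virial is a superposition of dilates of $X$. Indeed, set
$c_*:=\int_0^\infty a(\rho)\,d\rho/\rho$ and
$$W_R(x):=\int_0^RX(x/r)\,dr=x\int_{|x|/R}^\infty a(\rho)\,\frac{d\rho}\rho .$$
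This field is bounded and Lipschitz, $W_R=RW_1(\cdot/R)$, and
\begin{equation}\label{eq:W}
W_R(x)+\int_R^\infty X(x/r)\,dr=c_*x .
\end{equation}

\begin{Lemma}\label{lem:vir}
Let $\cV(u):=2sK(u)-\frac{N(p-1)}{p+1}\int|u|^{p+1}$. For all $u\in H^{2s}$ and
$R>0$,
$$\cB_{W_R}(u)=c_*\cV(u)-\int_R^\infty\cB_{X(\cdot/r)}(u)\,dr .$$
\end{Lemma}

\begin{proof}
For the nonlinear terms this follows by taking the divergence in \eqref{eq:W}. If
$u$ is a Schwartz function, then \eqref{eq:W} also gives
\begin{equation}\label{eq:quad}
\cK_{W_R}(u)+\int_R^\infty\cK_{X(\cdot/r)}(u)\,dr
=c_*\frac d{dr}\Big|_{r=1}K(u_r)=2sc_*K(u).
\end{equation}
By \eqref{eq:KS} and scaling,
$$|\cK_{X(\cdot/r)}(u)|\le\frac Cr\int a(|x|/r)|Gu|^2+Cr^{-1-2s}M(u).$$
The integral of the right hand side over $r\ge R$ is at most
$C(K(u)+R^{-2s}M(u))$. So all the terms in \eqref{eq:quad} are bounded quadratic
forms on $H^{2s}$, and the identity extends by density.
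\end{proof}

\section{Completion of the proof of Theorem \ref{th:main}}\label{s:main}

Write $d:=d(u_0)$ and define
\begin{align*}
P(t,r)&:=\cM_{X(\cdot/r)}(u(t)),\\
\Theta(t,r)&:=P(t,r)-(1+\lambda)P(t,4r)+\lambda P(t,16r)=r^{-1}\cM_Z(u(t)_r).
\end{align*}
Both functions are continuous on $[0,T)\times(0,\infty)$. They are bounded for $t$
in a compact interval, since $|X|\le1$ and $u(t)\in H^1$. By \eqref{eq:virial} and
\eqref{eq:scale},
$$\partial_tP=r^{-1-2s}\cB_X(u_r)-\frac1r\int a(|x|/r)\,(x\cdot\nabla V)\,|u|^2 .$$
By \eqref{eq:chi} and \eqref{eq:V}, the last integral is $O(\mu(u_r))$. It also
tends to zero as $r\to\infty$, uniformly in $t$. So \eqref{eq:mono} gives
\begin{align}
r^{2s}\partial_tP&\ge c\,|\Theta|-C(1+r^{2s})\frac{\mu(u_r)}r
&&\text{for all }r>0,\label{eq:P1}\\
r\,\partial_tP&\ge-o(1)&&\text{as }r\to\infty,\ \text{uniformly in }t.
\label{eq:P2}
\end{align}

Let $R>0$ be large, to be fixed shortly. Besides the functional $F$ in
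\eqref{eq:F}, we consider
\begin{gather*}
I(t):=\int_0^{16R}P\,dr=\cM_{W_{16R}}(u(t)),\qquad
J(t):=\int_R^{16R}P_-\,dr,\\
D(t):=\int_0^R\mathbf 1_{\{P(t,r)<0\}}\,|\Theta(t,r)|\,dr .
\end{gather*}

\emph{Step 1: the virial decreases linearly.} By \eqref{eq:crit} we have
$\cV(u)=4sE(u)-2s\int V|u|^2$. By \eqref{eq:mono},
$\cB_{X(\cdot/r)}(u)\ge-Cr^{-1-2s}$. By \eqref{eq:V},
$(W_R-c_*x)\cdot\nabla V\to0$ uniformly as $R\to\infty$. Hence \eqref{eq:virial}
and Lemma \ref{lem:vir} yield
$$I'\le c_*\Big(4sE(u_0)-\int(2sV+x\cdot\nabla V)|u|^2\Big)+o(1)\le-c_*d+o(1),$$
where $o(1)\to0$ as $R\to\infty$, uniformly in $t$. By \eqref{eq:P2} we also have
$J(t)\le J(0)+o(1)\,t$. We fix $R$ so that, on $[0,T)$,
\begin{equation}\label{eq:IJ}
I(t)\le I(0)-\frac{c_*d}2\,t,\qquad J(t)\le J(0)+\frac{c_*d}8\,t .
\end{equation}

\emph{Step 2: $D$ controls the virial.} We omit $t$ from the notation. If
$P(r)<0$, the definition of $\Theta$ gives
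$$P_-(r)=-(1+\lambda)P(4r)+\lambda P(16r)-\Theta(r)
\le2P_-(4r)+P_+(16r)+|\Theta(r)| .$$
Integrating over $\{r\in(0,R):P(r)<0\}$, we find
$$\int_0^RP_-\le\frac12\int_0^{4R}P_-+\frac1{16}\int_0^{16R}P_++D .$$
The first term on the right is at most $\frac12\int_0^RP_-+\frac12J$. Therefore
$$\int_0^{16R}P_-\le2J+\frac18\int_0^{16R}P_++2D,$$
and so $-I\le2J+2D$. With \eqref{eq:IJ}, this gives
\begin{equation}\label{eq:D}
D(t)\ge\frac{c_*d}8\,t-\frac{|I(0)|}2-J(0).
\end{equation}

\emph{Step 3: conclusion.} For each $r$ the function $P_-(\cdot,r)$ is locally
Lipschitz, and $\partial_tP_-=-\mathbf 1_{\{P<0\}}\partial_tP$ a.e. By
\eqref{eq:P1}, for $r\le R$,
$$\partial_t\big(r^{2s}P_-\big)\le
C(1+R^{2s})\frac{\mu(u_r)}r-c\,\mathbf 1_{\{P<0\}}|\Theta| .$$
We integrate in time and then in $r\in(0,R)$. By the last identity in
\eqref{eq:mu} and the conservation of mass,
$$F(t)\le F(0)+C(1+R^{2s})\,t-c\int_0^tD(t')\,dt'.$$
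By \eqref{eq:Mbound} we have $|P(0,r)|\le C(1+r^{-1})\|u_0\|_{H^{1/2}}^2$, and so
$$F(0)+|I(0)|+J(0)\le C_R\|u_0\|_{H^{1/2}}^2 .$$
Inserting \eqref{eq:D}, we arrive at
\begin{equation}\label{eq:final}
0\le F(t)\le C_R\big(1+\|u_0\|_{H^{1/2}}^2\big)(1+t)-c\,d\,t^2
\qquad\text{for all }t\in[0,T).
\end{equation}
Hence $T<\infty$, and Theorem \ref{th:main} is proved. \qed

\medskip
The radius $R$ depends only on the general constants and on a positive lower bound
for $d$. So the bound on $T$ given by \eqref{eq:final} is uniform for strong
solutions whose data lie in a small $H^s$-neighborhood of a given datum with
$d>0$ (and with mass less than $2m_*$, if $N=1$).

\section{Solutions in the energy space and proof of Theorem \ref{th:energy}}
\label{s:energy}

In this section $s>1/2$, \eqref{eq:crit} holds, and all functions are radial. The
local theory follows the classical scheme of \cite[Chapters 3 and 4]{Ca}, with a
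smoothing estimate of Kato--Yajima type \cite{KY} in place of Strichartz
estimates. For $n\in\mathbb N\cup\{\infty\}$ let $f_n(z):=\min\{|z|,n\}^{p-1}z$.
Uniformly in $n$,
\begin{equation}\label{eq:fn}
|f_n(z)-f_n(z')|\le C\big(|z|^{p-1}+|z'|^{p-1}\big)|z-z'| .
\end{equation}

\begin{Lemma}\label{lem:stab}
Let $u,v\in C([0,T_1];L^2)$ solve $\mathrm i\partial_tu=Hu+Vu-f_n(u)$, and suppose
that their $H^s$ norms are at most $B$. Then
$$\sup_{[0,T_1]}\|u-v\|_{L^2}\le C_{B,T_1}\|u(0)-v(0)\|_{L^2},$$
with a constant that does not depend on $n$.
\end{Lemma}

\begin{proof}
If $N=1$ then $H^s\subset L^\infty$, and Gronwall's inequality applies. Let
$N\ge2$ and fix $\sigma$ with
$$\max\Big\{\frac12,\frac{sN}{N+2s}\Big\}<\sigma<\min\Big\{s,\frac N2\Big\}.$$
Cho and Ozawa \cite{CO} proved that, for radial $g$ and $1/2<\sigma<N/2$,
\begin{equation}\label{eq:CO}
|g(x)|\le C|x|^{\sigma-N/2}\|g\|_{\dot H^\sigma}.
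\end{equation}
Hence $|u|^{p-1}+|v|^{p-1}\le C_B|x|^{-2b}$, where
$b:=s(1-2\sigma/N)\in(0,\sigma)$.

Let $\Phi(t,x)$ be radial in $x$, and set
$\widetilde\Phi(\omega):=\int e^{\mathrm it\omega}\Phi(t)\,dt$. Applying
\eqref{eq:CO} to the spatial Fourier transform of
$|x|^{-\sigma}\widetilde\Phi(\omega)$, we get
$$\Big\|\int e^{\mathrm itH}(-\Delta)^{\frac{s-\sigma}2}|x|^{-\sigma}\Phi(t)\,dt
\Big\|_{L^2}^2
\le C\int_0^\infty\rho^{2s-1}\|\widetilde\Phi(\rho^{2s})\|_{L^2}^2\,d\rho
\le C\|\Phi\|_{L^2_{t,x}}^2 .$$
We use the dual of this bound for frequencies $|\xi|\ge1$, and Hardy's inequality
for $|\xi|\le1$. This gives
$\||x|^{-\sigma}e^{-\mathrm itH}g\|_{L^2([0,1];L^2)}\le C\|g\|_{L^2}$. By
H\"older's inequality,
$$\||x|^{-b}e^{-\mathrm itH}g\|_{L^q([0,1];L^2)}\le C\|g\|_{L^2},
\qquad q:=2\sigma/b>2 .$$
Since $q'<q$, duality and the Christ--Kiselev lemma \cite{CK} give the
corresponding bounds for the Duhamel integral.

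Let $w:=u-v$ and, for $t_1\le\min\{1,T_1\}$,
$$\mathcal N:=\|w\|_{L^\infty([0,t_1];L^2)}+\||x|^{-b}w\|_{L^q([0,t_1];L^2)}.$$
This is finite by Hardy's inequality. Using \eqref{eq:fn}, we obtain
\begin{align*}
\mathcal N&\le C\|w(0)\|_{L^2}+Ct_1\mathcal N
+C\big\||x|^b(f_n(u)-f_n(v))\big\|_{L^{q'}([0,t_1];L^2)}\\
&\le C\|w(0)\|_{L^2}+C_B\,t_1^{1-2/q}\mathcal N .
\end{align*}
It remains to take $t_1$ small, depending on $B$, and to iterate.
\end{proof}

\emph{Local existence.} First let $u_0\in H^{2s}$, with $\|u_0\|_{H^s}\le B$ and
$B\ge1$. For finite $n$ the map $f_n$ is globally Lipschitz. So the truncated
equation has a global solution $u^n\in C(\R;H^{2s})\cap C^1(\R;L^2)$, which is
radial and conserves the mass and the truncated energy.

As long as $\|u^n\|_{H^s}\le2B$, the equation gives
$\|\partial_tu^n\|_{H^{-s}}\le C_B$. By interpolation,
$$\|u^n(t)-u_0\|_{L^2}+\|u^n(t)-u_0\|_{L^{p+1}}\le C_Bt^\delta$$
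for some $\delta>0$ and $t\le1$. The conservation laws then give
$\|u^n(t)\|_{H^s}^2\le B^2+C_Bt^\delta$, where $\|\cdot\|_{H^s}^2=M+K$. Thus
$\|u^n\|_{H^s}\le2B$ on an interval $[0,t_B]$ that depends only on $B$.

Lemma \ref{lem:stab}, applied to $u^n$ and its time translates, bounds
$\partial_tu^n$ in $L^\infty([0,t_B];L^2)$ uniformly in $n$. By the Sobolev
embedding and interpolation between $H^s$ and $H^{2s}$,
$$\|f_n(u^n)\|_{L^2}\le C\|u^n\|_{H^{2s/p}}^p
\le C_B\big(1+\|u^n\|_{H^{2s}}^{(2-p)_+}\big).$$
Since $(2-p)_+<1$, the equation bounds $u^n$ in $L^\infty([0,t_B];H^{2s})$. A
subsequence converges in $C([0,t_B];L^2_{\rm loc})$ to a strong solution of
\eqref{eq:main}.

For $u_0\in H^s$ we approximate the datum by functions in $H^{2s}$. By Lemma
\ref{lem:stab} the corresponding solutions converge in $C([0,t_B];L^2)$ to a
solution, and this solution is unique. Since $t_B$ depends only on the $H^s$ norm,
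the maximal solution satisfies $\|u(t)\|_{H^s}\to\infty$ as $t\to T$ if
$T<\infty$. It is a strong solution on all of $[0,T)$ if $u_0\in H^{2s}$.

\medskip
\emph{Finite time blow-up.} Let $u_0$ satisfy the hypotheses of the theorem. Take
$v_0^j\in H^{2s}$ converging to $u_0$ in $H^s$, and let $v^j$ be the corresponding
maximal solutions. By the remark that follows \eqref{eq:final}, for large $j$ their
lifespans are bounded by a common $T_*<\infty$.

Suppose that $T=\infty$, and let $B>\|u_0\|_{H^s}+1$. For large $j$ there is a first
time $t_j<T_*$ at which $\|v^j(t_j)\|_{H^s}=B$. By Lemma \ref{lem:stab} and
interpolation, $v^j(t_j)-u(t_j)\to0$ in $L^{p+1}$. The conservation laws for $v^j$
then give
$$B^2\le C(u_0)+\sup_{[0,T_*]}\|u\|_{L^{p+1}}^{p+1}.$$
This is false for large $B$. Hence $T<\infty$.

The same approximation on compact subintervals of $[0,T)$ shows that
$M(u(t))=M(u_0)$ and $E(u(t))\le E(u_0)$. In particular $K(u(t))\to\infty$ as
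$t\to T$.

\medskip
\emph{Concentration.} We follow the classical argument for $s=1$, see
\cite{MT,Ca}. Let $N\ge2$ and $t_j\to T$. Set $r_j:=K(u(t_j))^{-1/(2s)}\to0$ and
$w_j:=u(t_j)_{r_j}$. Then $K(w_j)=1$ and, by the energy inequality,
$\frac2{p+1}\int|w_j|^{p+1}\ge1-o(1)$.

Radial functions in $H^s$ embed compactly in $L^{p+1}$, see \cite{Li}. So a weak
limit $w$ of a subsequence satisfies $\frac2{p+1}\int|w|^{p+1}\ge1\ge K(w)$, and
\eqref{eq:GN} gives $M(w)\ge m_*$. Along this subsequence,
$$\liminf_j\int_{|x|<r}|u(t_j)|^2=\liminf_j\int_{|x|<r/r_j}|w_j|^2\ge m_* .$$
The sequence $t_j$ was arbitrary, so Theorem \ref{th:energy} is proved. \qed

\section{The supercritical half-wave equation and proof of Theorem \ref{th:half}}
\label{s:half}

Here the virial identity has a coercive term, and it is enough to let the radius
of localization shrink in time. Suppose by contradiction that $T=\infty$.

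\medskip
\emph{Step 1: coercivity.} This step is the usual variational argument, as in
\cite{BHL}. Set $\gamma:=N(p-1)/2>1$ and $y(u):=K(u)M(u)^\tau$. The sharp
Gagliardo--Nirenberg inequality can be written as
\begin{equation}\label{eq:g}
E(u)M(u)^\tau\ge g(y(u)),\qquad g(y):=\tfrac12y-C_*y^\gamma,
\end{equation}
with equality for the multiples of $Q$. The Pohozaev identity $\cV(Q)=0$ says that
$y(Q)$ is the maximum point of $g$, and $g(y(Q))=\frac{\gamma-1}{2\gamma}y(Q)$. In
particular, $E(u_0)<0$ implies \eqref{eq:below}.

By \eqref{eq:below}, \eqref{eq:g} and continuity, $y(u(t))>y(Q)$ for all $t$. Since
$\cV=2\gamma E-(\gamma-1)K$, there is $\delta>0$ such that
\begin{equation}\label{eq:coer}
c_*\cV(u(t))\le-2\delta K(u(t))\quad\text{and}\quad K(u(t))\ge\delta
\qquad\text{for all }t\ge0 .
\end{equation}

\emph{Step 2: the localized virial at every radius.} Set $b:=(N-1)(p-1)/2$. Our
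assumptions give $0<b<1$ and $p<3$. The one-dimensional Gagliardo--Nirenberg
inequality, applied to the radial profile of $\eta u$, gives
$$\int_{A_1}|u|^{p+1}\le C\|\eta u\|_{H^{1/2}}^{p-1}\|\eta u\|_{L^2}^2
\le CK(u)^{\frac{p-1}2}\int_{A_2}|u|^2 .$$
In the second inequality we used that $N\ge2$, so that the part of $u$ with
frequencies $|\xi|\le1$ is bounded in $C^1$ by $CK(u)^{1/2}$. Applying this to
$u_\rho$ and summing over $\rho\in2^{\mathbb Z}$, we obtain
$$\int|x|^b|u|^{p+1}\le CK(u)^{\frac{p-1}2}M(u).$$

By \eqref{eq:pos} and \eqref{eq:KS}, $\cK_{X(\cdot/r)}(u)\ge-Cr^{-2}$. By
\eqref{eq:pos} and \eqref{eq:chi},
$$\int_R^\infty\dive\big(X(x/r)\big)\,dr\le
C\int_0^{|x|/R}a(\rho)\,\frac{d\rho}\rho\le C\Big(\frac{|x|}R\Big)^b .$$
Let $I(t,R):=\cM_{W_R}(u(t))$ and write $K$ for $K(u(t))$. By Lemma \ref{lem:vir},
\eqref{eq:coer} and Young's inequality,
\begin{equation}\label{eq:It}
\partial_tI\le-2\delta K+CR^{-1}+CR^{-b}K^{\frac{p-1}2}
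\le-\delta K+C\big(R^{-1}+R^{-\ell}\big),
\end{equation}
where $\ell:=2b/(3-p)$. Note that $\ell>1$, because $N(p-1)>2$. Moreover
$\partial_RI=\cM_{X(\cdot/R)}(u)$, so \eqref{eq:Mbound} and \eqref{eq:scale} give
\begin{equation}\label{eq:IR}
|I|+R\,|\partial_RI|\le C(RK+1).
\end{equation}

\emph{Step 3: shrinking the radius.} By \eqref{eq:coer} and \eqref{eq:It}, we can
fix $R_0$ so large that $I(t,R_0)\to-\infty$ as $t\to\infty$. Let $v>0$ be small and
$t_0$ be large. For $t_0\le t<t_1:=t_0+R_0/v$, set
$$R(t):=R_0-v(t-t_0),\qquad z(t):=-R(t)^{\ell-1}I(t,R(t)).$$
For $R\le R_0$ we have $R^{-1}\le CR^{-\ell}$. If $v$ is small, \eqref{eq:It} and
\eqref{eq:IR} therefore give
$$-\frac d{dt}I(t,R(t))\ge\frac\delta2K-CR^{-\ell}
\ge c_1\frac{|I|}R-C_1R^{-\ell},$$
where $c_1$ and $C_1$ do not depend on $v$ or $t_0$. We also require that
$v(\ell-1)\le c_1/2$. Then
$$z'\ge\frac1{R}\Big(\frac{c_1}2|z|-C_1\Big).$$

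Choose $t_0$ such that $z(t_0)>2C_1/c_1$. Then $z(t)\ge z(t_0)>0$ on $[t_0,t_1)$.
Since $\ell>1$, it follows that $|I(t,R(t))|\to\infty$ as $t\to t_1$. This
contradicts \eqref{eq:IR}, because $K(u(t))$ is bounded on $[0,t_1]$. \qed

\section{Instability of ground states and proof of Corollary \ref{cor}}
\label{s:cor}

(i) In the case \eqref{eq:crit}, the Pohozaev identity gives $E(Q)=0$. Hence
$$E(aQ)=\tfrac12(a^2-a^{p+1})K(Q)<0 .$$
Also $aQ\in H^{2s}$, and $M(aQ)=a^2m_*<2m_*$ if $N=1$. So Theorem \ref{th:main}
applies, and so does Theorem \ref{th:energy} when $s>1/2$.

In the supercritical case we have $y(aQ)>y(Q)$. By the equality case in
\eqref{eq:g},
$$E(aQ)M(aQ)^\tau=g(y(aQ))<g(y(Q))=E(Q)M(Q)^\tau .$$
This is \eqref{eq:below}, and Theorem \ref{th:half} applies.

(ii) Let $v_\e:=u_\e(\e\,\cdot)$ and $V_\e:=V(\e\,\cdot)$. Let $\nu_\e$ be the
infimum of $\big(K(v)+\int V_\e|v|^2\big)/\|v\|_{L^{p+1}}^2$. It is attained at
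$v_\e$ for $\e>0$. Since $V_\e\ge V(0)$ and $V_\e\to V(0)$ boundedly, we have
$\nu_\e\to\nu_0>0$, as in \cite{FMV}.

Testing the equation of $v_\e$ with $v_\e$ gives
$$S_\e:=\int v_\e^{p+1}=K(v_\e)+\int V_\e v_\e^2 .$$
Set
$$k_\e:=\frac{K(v_\e)}{S_\e},\qquad l_\e:=\frac{V(0)M(v_\e)}{S_\e},\qquad
\vartheta:=\frac2{p+1},$$
so that $k_\e+l_\e\le1$. Using $(v_\e)_r$, with $r^{2s}=h$, as a competitor for
$\nu_0$, we find
$$\nu_0\,h^\vartheta\le\nu_\e\,(hk_\e+l_\e)\qquad\text{for all }h>0 .$$
Every limit point $(k,l)$ of $(k_\e,l_\e)$ thus satisfies $hk+l\ge h^\vartheta$ for
all $h>0$, with equality at $h=1$. Hence $k=\vartheta$ and $l=1-\vartheta$.

Since $V$ is nondecreasing, $\inf(2sV_\e+x\cdot\nabla V_\e)=2sV(0)$. The quantity
\eqref{eq:d}, computed with the potential $V_\e$, is therefore
$$d(av_\e)=2sa^2S_\e\big(l_\e-1+\vartheta a^{p-1}\big).$$
The last factor tends to $\vartheta(a^{p-1}-1)>0$ as $\e\to0$. Theorem
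\ref{th:energy} now gives the conclusion. \qed

\end{document}
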